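\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\bM}{\mathbf{M}}

\title[Uniform Anti-Canonical Non-Vanishing]{Uniform Non-Vanishing for Nef Anti-Canonical Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

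\begin{document}

\begin{abstract}
We prove that if $(X,\Delta)$ is a projective klt pair and $-(K_X+\Delta)$ is nef, then $-m(K_X+\Delta)$ has a non-zero section for an integer $m$ which depends only on the dimension and on the set of coefficients. The section can be chosen to be invariant under any given finite group, or nilpotent linear algebraic group, of automorphisms of the pair, with $m$ independent of the group.
\end{abstract}

\maketitle
\renewcommand{\thethm}{\Alph{thm}}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
The anti-canonical Non-Vanishing problem asks whether $\kappa(X,-(K_X+\Delta))\geq 0$ for every projective klt pair $(X,\Delta)$ such that $-(K_X+\Delta)$ is nef. Following work of Bauer--Peternell \cite{BP}, it was solved for rationally connected threefolds by Lazi\'c--Matsumura--Peternell--Tsakanikas--Xie \cite{LMPTX}. M\"uller \cite[Theorem A]{Mul} gave a positive answer in any dimension provided that $-(K_X+\Delta)$ is semiample on the general fibre of the MRC-fibration, and he deduced the case of all threefolds. More recently, OpenAI treated manifolds whose anti-canonical bundle has a smooth semipositive metric \cite{OAIa}. They also treated pairs with a bounded semipositive metric and non-zero holomorphic Euler characteristic \cite{OAIb}.

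These theorems provide a section of some unspecified multiple. At the two ends of the nef range one can also say \emph{which} multiple. If $-(K_X+\Delta)$ is big, this is Birkar's effective non-vanishing theorem \cite{Bir19}. If it is numerically trivial, this is the index theorem \cite{OAIi}. Our main result gives such a bound in the whole range.

Call a set $I\subseteq[0,1]\cap\Q$ \emph{admissible} if it is closed in $\R$ and satisfies the descending chain condition (DCC). Finite sets are admissible, and so is $\{1-\frac1k \mid k\geq1\}\cup\{1\}$.

\begin{theorem}\label{A}
For every $n\geq 1$ and every admissible set $I$ there is an integer $m=m(n,I)\geq1$ with the following property. If $(X,\Delta)$ is a projective klt pair of dimension $n$ with coefficients in $I$, and if $-(K_X+\Delta)$ is nef, then
\[
H^0\big(X,\OO_X(\lfloor -m(K_X+\Delta)\rfloor)\big)\neq0 .
\]
\end{theorem}

Thus the semiampleness hypothesis in M\"uller's theorem can be dropped, and its conclusion holds in a uniform degree. We assume no bound on the Cartier index or on the log discrepancies.

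\begin{corollary}\label{B}
For every $n$ there is an integer $m(n)\geq 1$ such that $|-m(n)K_X|\neq\emptyset$ for every smooth, or merely klt, projective variety $X$ of dimension $n$ with nef anti-canonical divisor.
\end{corollary}

M\"uller's second result \cite[Theorem C]{Mul} produces invariant sections for commutative linear groups when the anti-log canonical divisor is semiample. For klt pairs we extend it to the nef case and make it uniform, also in the group.

\begin{theorem}[Uniform Equivariant Non-Vanishing]\label{C}
In Theorem \ref{A}, the integer $m(n,I)$ can be chosen such that
\[
H^0\big(X,\OO_X(\lfloor -m(K_X+\Delta)\rfloor)\big)^H\neq0
\]
for every linear algebraic subgroup $H=R\times U\subseteq\Aut(X,\Delta)$, where $U$ is unipotent and the identity component of $R$ is a torus. This includes all finite groups and all nilpotent linear algebraic groups.
\end{theorem}

Theorem \ref{A} is not a statement about boundedness of complements as in \cite{Bir19}, because a log canonical complement need not exist (Example \ref{ex1}). Neither condition on $I$ can be omitted (Example \ref{ex2}). Theorem \ref{C} fails for semidirect products. It also fails for non-effective boundaries, which M\"uller allows in the semiample case (Example \ref{ex3}). Our integer $m$ is not explicit, and we leave open whether Theorem \ref{A} holds for log canonical pairs.

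\subsection{Overview of the methods used in the proof of Theorem A}

As in \cite{Mul}, the structure theorem of Matsumura--Wang \cite{MW} leads to an equivariant problem on a rationally connected pair. In Section \ref{s2} we control the finite covers in this reduction, whose degrees are unbounded, and we remove the group by a GIT quotient.

Sections \ref{s3} and \ref{s4} supply the qualitative non-vanishing that we need. The use of Euler characteristics and twisted differential forms goes back to \cite{DPS,LP,LMPTX}. The idea that minimal metrics on nef adjoint divisors have zero Lelong numbers is due to OpenAI, in their work on abundance \cite{OAIab}; see also \cite{CaoP}. We prove an anti-canonical version by means of an extremal problem.

The uniform bound is obtained in Section \ref{s5}. We round up the boundary, following Birkar \cite{Bir19}, until the underlying variety is $\eta$-lc for a fixed $\eta$. Pseudo-effective thresholds, used as in \cite{DHP,LMPTX}, then give Mori fibre spaces with bounded fibres. We conclude by a simultaneous induction for $-K_X$ and for all nef Weil divisors.

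\subsection{Conventions}

We work over $\C$. Unless stated otherwise, varieties are normal and projective, divisors have rational coefficients, and boundaries are effective. We may and do assume that admissible sets contain $0$ and $1$.

We write $|D|\neq\emptyset$ if $D+\dv(f)\geq0$ for some rational function $f\neq 0$. This property is preserved by sums, birational push-forwards and pull-backs. We call $D$ \emph{$\Q$-effective} if it holds for a positive multiple of $D$. On a rationally connected klt variety, numerical and $\Q$-linear equivalence agree.

A \emph{g-pair} $(X,B+\bM)$ is a generalised pair in the sense of \cite{BZ}. Here $\bM$ is a nef $\Q$-Cartier b-divisor, with trace $\bM_X$. The b-divisor of pull-backs of $N$ is denoted by $\overline N$. Log discrepancies are written $A_{X,B+\bM}(E)$ and $A_X(E)$. To \emph{extract} finitely many divisors means to pass to a $\Q$-factorial model over $X$ with exactly these exceptional divisors. This is possible when their log discrepancies for some klt g-pair are at most $1$.

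We freely use \cite{BCHM}, the ACC for log canonical thresholds and the global ACC \cite{HMX}, and the canonical bundle formula for g-pairs \cite{Fil}. We also use the following three theorems, which rest on recent preprints of OpenAI. Some input of this kind is unavoidable, since Theorem \ref{A} contains the klt case of (R3).
\begin{itemize}
\item[(R1)] Every $\Q$-factorial lc g-pair admits an MMP which terminates with a minimal model or a Mori fibre space \cite{OAIm}, \cite[Theorem A]{TX}.
\item[(R2)] If $(X,B)$ is lc and $K_X+B$ is nef, then $K_X+B$ is semiample \cite{OAIab}.
\item[(R3)] For connected projective slc pairs $(S,B)$ with $K_S+B\sim_\Q0$, of fixed dimension and with coefficients in a fixed finite set, there is a common $p\geq 1$ with $p(K_S+B)\sim0$ \cite{OAIi}.
\end{itemize}
Finally, we need the following theorems of Birkar.
\begin{itemize}
\item[(R4)] The $\epsilon$-lc Fano varieties of dimension $n$ are bounded \cite[Theorem 1.1]{Bir21}. If $X\to Z$ is a $\Q$-factorial $\epsilon$-lc Mori fibre space of dimension $n$, then $Z$ is $\delta(n,\epsilon)$-lc, and the multiplicities of the fibres over codimension one points are bounded in terms of $n,\epsilon$ \cite[Corollaries 1.2 and 1.3]{Bir23}.
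\item[(R5)] Fix $X$, $\epsilon>0$ and a bounded subset of $N^1(X)$. There is $\tau>0$ such that $(X,B+\tau D)$ is lc whenever $(X,B)$ is $\epsilon$-lc and $B,D\geq0$ have classes in this subset \cite[Theorem 1.8]{Bir21}.
\item[(R6)] Fix $n,p$. There is $m\geq 1$ such that $|-m(K_Y+B+\bM_Y)|\neq\emptyset$ for every lc g-pair of dimension at most $n$ with the following properties: $Y$ is of Fano type, $-(K_Y+B+\bM_Y)$ is nef, $p\bM$ is b-Cartier, and the coefficients of $B$ have the form $1-\frac{j}{pk}$ with $0\leq j\leq p$ and $k\geq 1$ \cite[Theorem 1.10]{Bir19}.
\end{itemize}

\renewcommand{\thethm}{\arabic{section}.\arabic{thm}}

\section{Reduction of Theorem A to the Rationally Connected Case}\label{s2}

\noindent
We first show that invariant sections can be obtained from ordinary sections on a quotient.

\begin{proposition}\label{git}
Let $(X,\Delta)$ be a klt pair with $L=-(K_X+\Delta)$ nef. Let $R\subseteq\Aut(X,\Delta)$ be a linear algebraic group whose identity component $T$ is a torus. Then there are a dominant rational map $X\dashrightarrow Y$ and a klt pair $(Y,\Delta_Y)$ with $-(K_Y+\Delta_Y)$ nef such that:
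\begin{itemize}
\item[(1)] the coefficients of $\Delta_Y$ have the form $1-\frac{1-b}{k}$, where $k\geq1$ is an integer and $b$ is zero or a coefficient of $\Delta$;
\item[(2)] if $m$ is even and $|-m(K_Y+\Delta_Y)|\neq\emptyset$, then $H^0(X,\lfloor mL\rfloor)^R\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
For a rational $m$-canonical form $\Omega$ put $A_\Omega(E)=1+\frac1m\ord_E\Omega$. We extend log discrepancies homogeneously to multiples of divisorial valuations, and by zero to the trivial valuation.

Write $\C(X)=\C(X)^T(t_1,\dots,t_r)$, where the $t_i$ are eigenfunctions whose weights form a basis of the character lattice. Put $\vartheta=\bigwedge d\log t_i$. The $T$-invariant rational $m$-canonical forms are the forms $\Omega=\vartheta^{\otimes m}\wedge\omega$, where $\omega$ is an $m$-canonical form of $\C(X)^T$. An invariant divisorial valuation $v$ is monomial in the $t_i$ over its restriction $w$ to $\C(X)^T$. Hence
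\begin{equation}\label{toric}
A_\Omega(v)=A_\omega(w).
\end{equation}

Let $\lambda$ be a non-trivial one-parameter subgroup, and let $v_\lambda$ be the order at $z=0$ along the generic orbit $z\mapsto\lambda(z)x$. The Hilbert--Mumford weight of $mL$ at a general point is the order along $v_\lambda$ of the invariant rational section $\Omega^{-1}$. As $v_\lambda$ is trivial on $\C(X)^T$, formula \eqref{toric} shows that this weight is $mA_{X,\Delta}(v_\lambda)>0$.

Fix an $R$-linearised ample divisor $D$ and put $L_\delta=L+\delta D$. The weights are rational piecewise linear functions of $\lambda$, so a general point is $L_\delta$-stable for $0<\delta\ll1$. Semistability of a point means that $0$ lies in the convex hull of a certain subset of the finitely many fixed point weights. Thus the semistable locus $X^{ss}$ is independent of $0<\delta\ll1$. Put $Y=X^{ss}/\!/T$. Then $\C(Y)=\C(X)^T$. All the $L_\delta$ descend to ample $\Q$-line bundles on $Y$, so $L$ descends to a nef one, $L_Y$.

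For divisible $m$, a local generator of $-mL_Y$ pulls back to a generator $\vartheta^{\otimes m}\wedge\omega$ of $m(K_X+\Delta)$. Define $\Delta_Y$ locally by $m\Delta_Y=-\dv\omega$. Then $-(K_Y+\Delta_Y)\sim_\Q L_Y$, and \eqref{toric} gives
\begin{equation}\label{toric2}
A_{X,\Delta}(v)=A_{Y,\Delta_Y}(w)\quad\text{whenever $v$ has a centre on $X^{ss}$.}
\end{equation}
Let $P$ be a prime divisor on a birational model $Y'\to Y$. The normalised main component of $X^{ss}\times_YY'$ surjects onto $Y'$, since good quotients map closed invariant sets to closed sets. So it contains an invariant prime divisor dominating $P$. By \eqref{toric2}, the pair $(Y,\Delta_Y)$ has positive log discrepancies. The case $Y'=Y$ gives (1), and in particular $\Delta_Y\geq 0$.

By \eqref{toric} and \eqref{toric2}, a section $\omega^{-1}$ of $\lfloor-m(K_Y+\Delta_Y)\rfloor$ gives an invariant section $s=\Omega^{-1}$ of $\lfloor mL\rfloor$ on $X^{ss}$. Fix a non-zero invariant section $s_0$ of a multiple of some $L_\delta$. For every divisible $j$, the product $s^js_0$ is an invariant section on $X^{ss}$ of a multiple of some $L_{\delta'}$ with $0<\delta'<\delta$. As $Y$ is the $\operatorname{Proj}$ of the corresponding invariant ring, a power of $s^js_0$ extends to $X$. Letting $j\to\infty$, we see that $s$ has no poles on $X$.

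Finally, replace $(Y,\Delta_Y)$ by its crepant quotient by the finite group $R/T$. This preserves (1). If $\omega$ is $R$-invariant, then $R$ changes $\vartheta^{\otimes m}\wedge\omega$ at most by a factor $(\pm1)^m$. This gives (2).
\end{proof}

\begin{corollary}\label{equiv}
If Theorem \ref{A} holds for all pairs, then so does Theorem \ref{C}. The same implication holds within the class of rationally connected pairs.
\end{corollary}

\begin{proof}
If $I$ is admissible, so is $\{1-\frac{1-b}k\mid b\in I,\ k\geq1\}$. Thus Proposition \ref{git} gives a uniform $m$ with $H^0(X,\lfloor mL\rfloor)^R\neq0$. The unipotent group $U$ acts on this space and hence fixes a non-zero vector.
\end{proof}

\begin{theorem}[Matsumura--Wang \cite{MW}]\label{mw}
A klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef has a finite quasi-\'etale cover $(X',\Delta')$ whose MRC-fibration is a fibre bundle $X'\to Y$. The base $Y$ is klt with $K_Y\sim_\Q0$. The fibre $(F,\Delta_F)$ is a rationally connected klt pair with $-(K_F+\Delta_F)$ nef. The bundle of pairs is associated with a representation $\rho\colon\pi_1(Y)\to\Aut(F,\Delta_F)$.
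\end{theorem}

Moreover, a subgroup of finite index in the image of $\rho$ is commutative and lies in the linear algebraic group $\Aut^0(F)$. This is shown in \cite[proof of Theorem 2.2]{Mul}, using \cite{GGK}. We have no bound for the degree of $X'\to X$, so we cannot simply take the norm of a section on $X'$.

\begin{theorem}\label{red}
If Theorem \ref{A} holds for rationally connected pairs, then it holds in general.
\end{theorem}

\begin{proof}
By \cite[Theorem 1.5]{GKPa}, $X$ has a quasi-\'etale cover all of whose quasi-\'etale covers are \'etale. Apply Theorem \ref{mw} to that cover. As $F$ is simply connected, every further quasi-\'etale cover of $X'$ comes from an \'etale cover of $Y$. We may therefore assume that $X'\to X$ is Galois, with group $\Gamma$, and that $\rho$ has torsion-free image in a connected commutative linear algebraic group $C\subseteq\Aut(F,\Delta_F)$.

The group $\Gamma$ permutes the fibres of $X'\to Y$ and so acts on $Y$. Pull the bundle back to an equivariant resolution $\hat Y\to Y$ which is an isomorphism over $Y_{\rm reg}$. Let $G\subseteq\Aut(F,\Delta_F)$ be the stabiliser of the restriction of a $\Gamma$-invariant ample class. It is a linear algebraic group containing $C$. The bundle is associated with a $\Gamma$-equivariant holomorphic principal $G$-bundle $\mathcal P$ on $\hat Y$.

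\medskip
\emph{Claim:} We may choose $\rho\colon\pi_1(\hat Y)\to C$ such that $\Gamma$ preserves the induced flat structure on $\mathcal P$.
\medskip

This is an elementary case of Simpson's canonical connection \cite{Sim}. Write $\rho=\exp\ell$ with $\ell\in H^1(\hat Y,\C)\otimes\operatorname{Lie}C$. Adding holomorphic one-forms to $\ell$ does not change the holomorphic bundle. So we may assume that the toral part of $\rho$ is unitary and that the unipotent part of $\ell$ has type $(0,1)$.

Every associated flat vector bundle is then a direct sum of bundles $\xi\otimes(\C^r,d+\theta)$. Here $\xi$ is a unitary flat line bundle and $\theta$ is a strictly triangular matrix of antiholomorphic one-forms. This class of flat bundles is closed under duals, tensor products and pull-back by $\Gamma$. All their holomorphic sections are flat. Indeed, there are none if $\xi$ is non-trivial. If $\xi$ is trivial, solve $\bar\partial s=-\theta s$ one row at a time and use that a $\bar\partial$-exact antiholomorphic form vanishes. Using a faithful representation of $G$, we conclude that the isomorphisms $\mathcal P\cong\gamma^*\mathcal P$, $\gamma\in\Gamma$, are flat. This proves the Claim.

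Let $\Pi$ be the group of pairs consisting of an element of $\Gamma$ and a lift of it to the universal cover of $\hat Y$. By the Claim, $\rho$ extends to a homomorphism $\Pi\to G$ which describes the action of $\Gamma$ on the bundle. Let $H$ be the Zariski closure of its image. The closure of $\rho(\pi_1(\hat Y))$ is a commutative normal subgroup of finite index in $H$. Let $U$ be its unipotent part.

The vector group $U$ is spanned by the image of the lattice $H_1(\hat Y,\Z)/\text{torsion}$, compatibly with conjugation by $\Pi$. This lattice has rank at most $2n$, because $Y$ is klt with $K_Y\sim_\Q0$. The group $\Pi$ acts on it through a finite group, whose order is bounded in terms of $n$ by Minkowski's theorem. Hence the centraliser $H_1$ of $U$ has bounded index in $H$. By the Levi decomposition, $H_1=R\times U$, where the identity component of $R$ is a torus.

Corollary \ref{equiv} provides a non-zero $H_1$-invariant section of $\lfloor-m(K_F+\Delta_F)\rfloor$ with $m$ bounded. The product of its translates under $H/H_1$ is $H$-invariant, and its degree $m_1$ is still bounded. It defines a $\Gamma$-invariant section of $\lfloor-m_1(K_{X'/Y}+\Delta')\rfloor$ over $Y_{\rm reg}$, which extends to $X'$ by normality.

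The quotient $Y/\Gamma$ with its branch divisor is a klt Calabi--Yau pair with standard coefficients. By the global ACC and (R3), a bounded multiple of $K_Y$ has a $\Gamma$-invariant generator. Combining the two, we obtain a non-zero $\Gamma$-invariant section of $\lfloor-m_2(K_{X'}+\Delta')\rfloor$ with $m_2$ bounded. It descends to $X$, since $X'\to X$ is quasi-\'etale.
\end{proof}

\section{Minimal Metrics on the Anti-Canonical Bundle}\label{s3}

\noindent
We refer to \cite{Dem} for the analytic background. Metrics are written $e^{-\phi}$, and $\log|z|^2$ has Lelong number one.

Let $X$ have canonical singularities and suppose that $L=-K_X$ is nef. Let $\pi\colon W\to X$ be a resolution which is an isomorphism over $X_{\rm reg}$. Let $\phi$ be a psh weight with minimal singularities on $\pi^*L$. Write $\phi=\phi_0+\varphi$ with $\phi_0$ smooth and $\varphi\leq0$. The metric $e^{-\phi}$ defines a measure $\mu$ on $X_{\rm reg}$.

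\begin{proposition}\label{lelong}
If $e^{-p\varphi}\in L^1(\mu)$ for some $p>0$, then all Lelong numbers of $\phi$ vanish.
\end{proposition}

\begin{proof}
Otherwise $c=\sup\{p\mid e^{-p\varphi}\in L^1(\mu)\}$ is positive and finite. By strong openness \cite{GZ}, $e^{-c\varphi}$ is not $\mu$-integrable near some point $w\in W$. Fix $0<p_0<c$ and normalise $\mu$ to have mass one. Choose an ample line bundle $H$ on $X$ such that $kL+H$ is globally generated for all divisible $k$. Let $\phi_H$ be a smooth weight on $H$ with positive curvature $\omega$. Below, $k>c+1$ is divisible and the constants $C$ do not depend on $k$.

\medskip
\emph{Step 1: An extremal section.} For $\sigma\in H^0(X,kL+H)$ and $0<p<c$ put
\[
x_\sigma=\tfrac1k\log\big(1+|\sigma|^2e^{-k\phi-\phi_H}\big)\geq0,\qquad \Phi_p(\sigma)=\int e^{px_\sigma}\,d\mu .
\]
The function $\Phi_p$ is finite and continuous, and it increases strictly to infinity along rays. So $S=\{\Phi_{p_0}\leq2\}$ is a compact neighbourhood of $0$. If $\sigma$ does not vanish at $\pi(w)$, then $\Phi_p(\sigma)\to\infty$ as $p\to c$. Hence we can choose $p=p_k\in(p_0,c)$ with $\max_S\Phi_p\geq k$.

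Let $\sigma=\sigma_k$ attain this maximum. Then $\Phi_{p_0}(\sigma)=2$. Put $x=x_k=x_\sigma$ and $\psi=\psi_k=\phi+x$. Since $k\psi+\phi_H=\log(e^{k\phi+\phi_H}+|\sigma|^2)$, we have $dd^c\psi\geq-\omega/k$.

The bound on $\Phi_{p_0}$ and the compactness of families of quasi-psh functions show that $\psi_k\leq\phi_0+C$. Also $\psi_k\geq\phi$. So along a subsequence, $\psi_k$ converges in $L^1$ and almost everywhere to a psh weight on $\pi^*L$. By minimality of $\phi$, this limit is at most $\phi+b-1$ for some constant $b\geq1$. As $e^{p_0x_k}\leq Ce^{-p_0\varphi}$, dominated convergence gives
\[
\eta_k:=\int_{\{x_k\geq b\}}e^{p_0x_k}\,d\mu\longrightarrow0 .
\]
For measurable sections put $\langle u,v\rangle_r=\int u\bar v\,e^{-k\psi-\phi_H+rx}d\mu$. Since $|\sigma|^2e^{-k\psi-\phi_H}=1-e^{-kx}$, we have $\Phi_r(\sigma)-1\leq\|\sigma\|_r^2\leq\Phi_r(\sigma)$ for $0<r<c$. Thus
\begin{equation}\label{norms}
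1\leq\|\sigma\|_{p_0}^2\leq2,\qquad k-1\leq\|\sigma\|_p^2<\infty .
\end{equation}

\emph{Step 2: Cutting off.} Fix a smooth function $\chi\colon\R\to[0,1]$ which equals $1$ on $(-\infty,b]$ and $0$ on $[b+1,\infty)$. We claim that there is $\sigma'\in H^0(X,kL+H)$ such that $u=\chi(x)\sigma-\sigma'$ satisfies $\|u\|_c^2\leq C\eta_k$.

On a smooth affine open subset of $X$, view sections of $kL+H$ as top forms with values in $(k+1)L+H$. Put $h(x)=cx+1-e^{-x}$, so that $c\leq h'\leq c+1$. The weight $\Xi=k\psi+\phi_H+\phi-h(x)$ satisfies
\begin{align*}
dd^c\Xi&=(k-h')\,dd^c\psi+\omega+(1+h')\,dd^c\phi+e^{-x}dx\wedge d^cx\\
&\geq\tfrac ck\,\omega+e^{-x}dx\wedge d^cx .
\end{align*}
H\"ormander's estimate gives a solution of $\bar\partial u=\chi'(x)\,\bar\partial x\wedge\sigma$ with
\[
\|u\|_c^2\leq\int|u|^2e^{-\Xi}\leq C\int\chi'(x)^2e^{x}|\sigma|^2e^{-\Xi}\leq C\mu(x\geq b)\leq C\eta_k .
\]
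To justify this for singular $\phi$, work on relatively compact Stein subdomains with smooth psh weights $\phi_j\downarrow\phi$, and define $x,\psi,\Xi$ by the same formulae. The resulting weights decrease to $\Xi$ and the resulting functions increase to $x$. So the bound $C\mu(x\geq b)$ is uniform, and we can take weak limits. The holomorphic section $\sigma'=\chi(x)\sigma-u$ is locally square integrable on $X_{\rm reg}$, so it extends to $X$.

\medskip
\emph{Step 3: A variation.} Put $\tau=\sigma-2\sigma'=(1-2\chi(x))\sigma+2u$. By \eqref{norms} and Step 2, for $k\gg0$ we have
\begin{align*}
\operatorname{Re}\langle\tau,\sigma\rangle_{p_0}&\leq-1+2\eta_k+C\sqrt{\eta_k}<0,\\
\operatorname{Re}\langle\tau,\sigma\rangle_{p}&\geq\|\sigma\|_p^2-2e^{c(b+1)}-C\sqrt{\eta_k}\,\|\sigma\|_p>0 .
\end{align*}
Let $r\in\{p_0,p\}$. Then $\|\tau\|_r<\infty$, and $|(1+y)^{r/k}-1|\leq|y|$ for $y\geq-1$. So by dominated convergence, the derivative of $t\mapsto\Phi_r(\sigma+t\tau)$ at $0$ is $\frac{2r}k\operatorname{Re}\langle\tau,\sigma\rangle_r$. For small $t>0$, the section $\sigma+t\tau$ therefore lies in $S$ and has a larger value of $\Phi_p$ than $\sigma$. This is a contradiction.
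\end{proof}

\section{Pseudo-Effective Divisors on Rationally Connected Varieties}\label{s4}

\begin{definition}
Let $X$ be a $\Q$-factorial, rationally connected klt variety.
\begin{itemize}
\item[(1)] We call $X$ \emph{gCY} if there is a klt g-pair with $K_X+B+\bM_X\equiv0$.
\item[(2)] We call $X$ \emph{potentially klt} if there are $\gamma>0$ and g-pairs $(X,B_i+\bM_i)$ such that $A_{X,B_i+\bM_i}\geq\gamma A_X$ and $D_i:=K_X+B_i+\bM_{i,X}\to0$ in $N^1(X)$.
\end{itemize}
\end{definition}

The second notion is a variant of the one in \cite{ChP}. The goal of this section is the following result.

\begin{theorem}\label{psef}
Every pseudo-effective divisor on a gCY variety is $\Q$-effective.
\end{theorem}

If $X$ is klt and $D$ is a fixed $\Q$-Cartier divisor on a birational model, then $|\ord_ED|\leq CA_X(E)$ for all $E$. So the log discrepancies of two klt g-pairs on birational varieties are bounded by multiples of each other. In particular, gCY varieties are potentially klt. Both properties pass to a $\Q$-factorial terminalisation. In positive dimension, the canonical divisor of the terminalisation is not pseudo-effective.

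\begin{lemma}\label{pot}
Let $X$ be potentially klt.
\begin{itemize}
\item[(1)] There is $\epsilon>0$ such that every $\Q$-factorial birational contraction $X'$ of $X$ is $\epsilon$-lc and potentially klt.
\item[(2)] Let $H$ be big and $t\in\Q_{\geq0}$. For all small rational $\lambda>0$ there is a big divisor $\Theta\geq0$ with $K_X+\Theta\sim_\Q\lambda(H+tK_X)$ and $A_{X,\Theta}\geq\frac\gamma4A_X$. In particular, some $(H+tK_X)$-MMP terminates.
\item[(3)] Let $f\colon X\to Z_0$ be a contraction such that $-K_X$ is $f$-big. Then $X$ is of Fano type over $Z_0$. Moreover, there is a birational morphism $Z\to Z_0$ with $Z$ potentially klt such that every vertical prime divisor of $X$ dominates a prime divisor of $Z$.
\end{itemize}
If $X$ is gCY, then $X'$ is gCY and $Z$ can be chosen gCY.
\end{lemma}

\begin{proof}
(1) Let $p,q$ be the projections from a common resolution. The divisors $p^*D_i-q^*D_i'$ are $q$-exceptional and tend to zero. So for $i\gg0$ we have $A_{X'}\geq A_{X',B_i'+\bM_i}\geq\frac\gamma2A_X$.

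(2) Write $H\sim_\Q H_1+G$ with $H_1$ ample and $G\geq0$. Then
\[
\lambda(H+tK_X)\sim_\Q K_X+(1-\lambda t)(B_i+\bM_{i,X})+\lambda G+\big(\lambda H_1-(1-\lambda t)D_i\big).
\]
Take $\lambda$ so small that $\lambda t<1$ and $\lambda\ord_EG\leq\frac\gamma2A_X(E)$ for all $E$. Then take $i$ so large that the last bracket is ample. Its sum with $(1-\lambda t)\bM_i$ is nef and big on a resolution. Hence this sum has an effective representative which lowers the log discrepancies by at most $\frac\gamma4A_X$.

(3) Take $H_0$ ample with $f^*H_0-K_X$ big. By (2) we get $K_X+\Theta_\lambda\sim_\Q\lambda f^*H_0$, which proves the first assertion. The canonical bundle formula gives klt g-pairs on $Z_0$ with log canonical class $\lambda H_0$ and log discrepancies
\[
A_\lambda(P)=\inf\big\{A_{X,\Theta_\lambda}(E)/k\ \big|\ \ord_E|_{\C(Z_0)}=k\ord_P\big\}.
\]
Thus $A_\lambda\geq\frac\gamma4A_{\lambda_0}$ for a fixed $\lambda_0$. Also $A_\lambda(P)\leq1$ if $P$ is dominated by a divisor of $X$. Only finitely many such $P$ are exceptional over $Z_0$. Extract them and let $\lambda\to0$.

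In the gCY case, use the given klt g-pair in (1) and (3) instead.
\end{proof}

\begin{lemma}\label{mfs}
Given $n$ and $\epsilon$, there is $q\geq 1$ with the following property. Let $f\colon X\to Z$ be a $\Q$-factorial $\epsilon$-lc Mori fibre space of dimension $n$. Let $N$ be an integral divisor with $N+aK_X\equiv_Z0$. Then $qa\in\Z$. If $a=0$, then $qN\sim f^*N_Z$ for an integral divisor $N_Z$.
\end{lemma}

\begin{proof}
By (R4), the smooth locus of a general fibre $F$ contains a complete curve of bounded anti-canonical degree. This bounds the denominator of $a$.

If $a=0$, then $N\sim_{\Q,Z}0$, so $N|_F$ is torsion, of order $r$ say. The associated cyclic cover is an $\epsilon$-lc Fano variety whose volume is $r$ times that of $F$. Hence $r$ is bounded by (R4). Now $rN$ is linearly equivalent to a vertical integral divisor, which is the pull-back of a $\Q$-divisor on $Z$. The denominators of the latter are bounded, because the multiplicities of the fibres are bounded by (R4).
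\end{proof}

\begin{definition}
Let $N$ be a divisor on $X$. A \emph{reduction} of $N$ consists of a dominant rational map $g\colon X\dashrightarrow Z$ to a potentially klt variety and a pseudo-effective divisor $N_Z$ on $Z$ such that:
\begin{itemize}
\item the general fibre of $g$ is irreducible, uniruled and of positive dimension;
\item every prime divisor of $X$ dominates either $Z$ or a prime divisor of $Z$;
\item $N\sim_\Q g^*N_Z+G$ with $G\geq0$.
\end{itemize}
\end{definition}

By the second condition, reductions can be composed. We may also replace $Z$ by a terminalisation. If $N_Z$ is $\Q$-effective, then so is $N$.

When $N$ is pseudo-effective and $K_X$ is not, we put
\[
a(N)=\max\{a\geq0\mid N+aK_X\text{ is pseudo-effective}\}.
\]

\begin{lemma}\label{thr}
Let $X$ be potentially klt with $K_X$ not pseudo-effective, and let $N$ be pseudo-effective. Then $a=a(N)$ is rational and $N+aK_X$ has a reduction. If $X$ is gCY, the target of the reduction can be chosen gCY.
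\end{lemma}

\begin{proof}
We may assume that $N$ is integral. Take $\epsilon$ from Lemma \ref{pot}(1) and $q$ from Lemma \ref{mfs}. Choose a rational $a'>a$ with $(a,a')\cap\frac1q\Z=\emptyset$. For a small ample divisor $H$, an $(N+H+a'K_X)$-MMP ends with a Mori fibre space $X_0\to Z_0$. On it, $N+a_0K_{X_0}\equiv_{Z_0}0$ for some $a_0\in[a,a')\cap\frac1q\Z$. Thus $a=a_0$.

Choose $D\sim_\Q N+aK_X$ whose push-forward to $X_0$ is vertical. On a common resolution, the restriction of $D$ to a very general fibre is pseudo-effective and exceptional over the fibre of $X_0$. Hence it is effective. So the horizontal part of $D$ is effective.

Let $E$ be the sum of the horizontal divisors contracted by $X\dashrightarrow X_0$. Let $H_1$ be the strict transform of a general very ample divisor on $X_0$. An $(H_1+E)$-MMP contracts exactly $E$ and ends with a model $X_1$ which maps to $X_0$. This morphism is an isomorphism over the generic point of $Z_0$. So Lemma \ref{pot}(3) applies to $X_1\to Z_0$ and yields $Z\to Z_0$.

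As $X_1$ is of Fano type over $Z_0$, the vertical divisor $D_{X_1}$ has a good minimal model $X_2$ over $Z_0$. Thus $D_{X_2}$ is the pull-back of a divisor $N_2$ on a birational model of $Z_0$. The divisor $N_2$ is pseudo-effective because $D$ is. Let $N_Z$ be the trace of $\overline{N_2}$ on $Z$, and let $g\colon X\dashrightarrow Z$ be the induced map. Every vertical prime divisor of $X$ appears on $X_1$, and $X_1\dashrightarrow X_2$ is $D$-negative. Therefore $D\geq g^*N_Z$.
\end{proof}

We will need two positivity results. Let $h\colon W\to Z'$ be an equidimensional toroidal contraction, where $W$ has quotient singularities and $Z'$ is smooth with toroidal boundary $\Sigma$. Every fibration is birationally dominated by one of this kind \cite{AK}. Put $V=h^{-1}(\Sigma)_{\rm red}$. The foliation defined by $h$ has canonical divisor
\[
K_\FF=K_W+V-h^*(K_{Z'}+\Sigma)\leq K_{W/Z'} .
\]
Let $M$ be a nef divisor on $W$.
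\begin{itemize}
\item[(R7)] If $(W,G)$ is klt and $K_W+G+M$ is pseudo-effective on a very general fibre, then $K_\FF+G+M$ is pseudo-effective. This is \cite[Theorem 3.4]{CP}, applied on a resolution after adding a small ample divisor. Real coefficients are therefore allowed in $G$.
\item[(R8)] If a $(K_W+V+M)$-MMP over $Z'$ ends with a minimal model over $Z'$, then the push-forward of $K_\FF+M$ to that model is nef. This follows from the MMP and the cone theorem for algebraically integrable generalised foliated quadruples \cite[Sections 7--9]{CHLX}: all negative extremal rays lie in fibres.
\end{itemize}
If $K_W+M$ is pseudo-effective on a very general fibre, an MMP as in (R8) exists. Indeed, add the pull-back of a sufficiently ample divisor and use (R7), (R1) and the bound on lengths of extremal rays.

\begin{proof}[Proof (of Theorem \ref{psef})]
We use induction on $n=\dim X$, the case $n=0$ being trivial. Apply Lemma \ref{thr} on a terminalisation and use the induction hypothesis. It follows that every pseudo-effective divisor $N$ on a gCY variety of dimension $n$ can be written as
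\begin{equation}\label{dec}
N\sim_\Q-aK_X+G,\qquad a\in\Q_{\geq0},\quad G\geq0 .
\end{equation}
It remains to treat $L=-K_X$. Assume for a contradiction that $L$ is not $\Q$-effective. For small $t>0$ we have $tL\equiv K_X+(1+t)(B+\bM_X)$, and this g-pair is klt. So by (R1) we may assume that $L$ is nef.

\medskip
\emph{Step 1: If $N$ and $L-N$ are pseudo-effective, then $N\equiv aL$ for some $a\in\Q_{\geq 0}$.}

Adding the decompositions \eqref{dec} of $N$ and $L-N$ gives $(1-a-a')L\sim_\Q G+G'$. If $G+G'\neq0$, then $1-a-a'>0$ and $L$ is $\Q$-effective. So $G=0$.

\medskip
\emph{Step 2: Let $\pi_1\colon X_1\to X$ extract one divisor $E$, with $X_1$ potentially klt. Suppose that $N=\pi_1^*L-sE$ is pseudo-effective for some rational $s>A_X(E)-1$. Then $L$ has a reduction. Its target can be chosen gCY if $X_1$ is gCY.}

We have $-K_{X_1}=N+bE$ with $b>0$, so $K_{X_1}$ is not pseudo-effective. For $a=a(N)$, the divisor $N+aK_{X_1}=(1-a)N-abE$ is pseudo-effective. Hence $a<1$. Now apply Lemma \ref{thr} and push forward to $X$.

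\medskip
\emph{Step 3: If $\bM$ is a nef b-divisor with $\bM_X\equiv L$, then $A_{X,\bM}\geq1$. In particular, $X$ is canonical.}

Otherwise, a computation on a log resolution gives a rational convex combination $\bM'$ of $\bM$ and $\overline L$ such that $(X,\bM')$ is klt and $A_{X,\bM'}(E)<1$ for some $E$. The extraction $X_1$ of $E$ is gCY. Moreover $\bM'_{X_1}\equiv\pi_1^*L-sE$ with $s>A_X(E)-1$. By Step 2 and induction, $L$ is $\Q$-effective, contrary to our assumption.

\medskip
\emph{Step 4: The divisor $L$ has no reduction.}

Otherwise choose a reduction $g\colon X\dashrightarrow Z$ with $\dim Z$ minimal and $Z$ terminal. As $N_Z$ is not $\Q$-effective, $\dim Z>0$. Minimality and Lemma \ref{thr} give $a=a(N_Z)>0$. Hence
\begin{equation}\label{dom}
L+a\,g^*K_Z\quad\text{is pseudo-effective.}
\end{equation}
Choose a model $h\colon W\to Z'$ as above which dominates a smooth model of $g$. Let $\pi\colon W\to X$ and $\beta\colon Z'\to Z$ be the birational morphisms, and let $F$ be a very general fibre of $h$.

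The divisor $K_F$ is not pseudo-effective, because $F$ maps birationally onto a smooth uniruled variety. On the other hand, $K_W+\pi^*L$ is effective by Step 3. So there is a smallest $t\in(0,1]$ for which $K_F+t\pi^*L|_F$ is pseudo-effective. This $t$ is rational, by the first paragraph of the proof of Lemma \ref{thr}. Indeed, the MMPs for $K_F+t'\pi^*L|_F$ with $t'<t$ do not decrease generalised log discrepancies, so Lemma \ref{mfs} applies to their outcomes with a fixed $\epsilon$.

By (R8), $K_\FF+t\pi^*L$ becomes nef on a relative minimal model $W'$. Let $\mathbf P$ be the resulting nef b-divisor. Then
\begin{equation}\label{PW}
\mathbf P_W\leq K_\FF+t\pi^*L .
\end{equation}

We claim that $\mathbf P\not\equiv0$. Let $Q=h^*P_\sigma(\beta^*N_Z)$, where $P_\sigma$ is the positive part of the divisorial Zariski decomposition \cite{Nak}. Since $N_Z$ is not $\Q$-effective, $Q\not\equiv0$. Since $h$ is equidimensional, $Q$ lies in the closed movable cone. Hence $Q\leq\pi^*\pi_*Q\leq\pi^*g^*N_Z$. So $\pi^*L\sim_\R Q+G'$ with $G'\geq0$. For small $s>0$, (R7) shows that
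\[
K_\FF+t\pi^*L-sQ\equiv K_\FF+sG'+(t-s)\pi^*L
\]
is pseudo-effective. A non-zero class in the closed movable cone has non-zero push-forward under a birational contraction. Pushing forward to $W'$ thus proves the claim.

By \eqref{PW} we have $\mathbf P_X\leq(t-1)L-g^*K_Z$. Together with \eqref{dom}, this shows that $L-a\mathbf P_X$ is pseudo-effective. By Step 1 and the claim, $\mathbf P_X\equiv\lambda L$ with $\lambda\in\Q_{>0}$. By Step 3, $K_W+\frac1\lambda\mathbf P_W$ is pseudo-effective. Now \eqref{PW} shows that $K_F+\frac t{1+\lambda}\pi^*L|_F$ is pseudo-effective. This contradicts the choice of $t$.

\medskip
\emph{Step 5: The hypothesis of Proposition \ref{lelong} holds.}

From now on, let $\pi\colon W\to X$ and $\phi$ be as in Section \ref{s3}. For a prime divisor $E$ over $X$, let $\nu(E)$ be the generic Lelong number of $\phi$ along $E$. On a model containing $E$, the pull-back of $L$ minus $\nu(E)E$ is pseudo-effective. By Step 1, $\nu$ therefore vanishes on the divisors of $X$.

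By Nadel vanishing and Demailly's approximation theorem \cite{Dem}, there is an ample divisor $H$ on $W$ such that $\OO_W(k\pi^*L+H)\otimes\JJ(k\phi)$ is globally generated for all divisible $k$, and
\[
k\nu(E)-A_W(E)\leq\ord_E\JJ(k\phi)\leq k\nu(E).
\]
Let $k\bM_k$ be the free b-divisor defined by this sheaf. Then $\bM_{k,X}=L+\frac1k\pi_*H$. For $c\geq 0$ in a bounded range we get
\begin{equation}\label{app}
\big|A_{X,c\bM_k}-(A_X-c\nu)\big|\leq\tfrac CkA_X .
\end{equation}

Let $c_1$ be the largest number in $[0,1]$ with $A_X-c_1\nu\geq1$. Take a rational $c\in[\frac34c_1,c_1)$, or $c=0$ if $c_1=0$. By \eqref{app}, $A_{X,c\bM_k}\geq\frac34$ for $k\gg0$. So $(X,cD_k)$ is $\frac12$-lc, where $D_k$ is the trace of a general effective representative of $\bM_k$ with small coefficients. By (R5), $(X,(c+\tau)D_k)$ is lc for some $\tau>0$ independent of $c$ and $k$. Letting $k\to\infty$ and then $c\to c_1$, we obtain
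\[
A_X\geq(c_1+\tau)\nu .
\]

Suppose that $c_1<1$. Choose a rational $c$ with $c_1<c<\min\{1,c_1+\tau\}$, and a divisor $E$ with $A_X(E)-c\nu(E)<1$. Consider the g-pairs $(X,c\bM_k+(1-c)\overline L)$ for $k\gg0$. By \eqref{app}, their log discrepancies are at least $\gamma A_X$ for a fixed $\gamma>0$, and that of $E$ is less than $1$. Their log canonical classes tend to zero. So the extraction of $E$ is potentially klt. Step 2, with $A_X(E)-1<s\leq\nu(E)$, now gives a reduction of $L$. This contradicts Step 4.

Hence $A_X\geq(1+\tau)\nu$. Locally on $W$ put $\phi_k=\frac1k\log\sum|f_j|^2$, where the $f_j$ generate $\JJ(k\phi)$. Let $J$ be a local equation of the effective $\Q$-divisor $K_{W/X}$. Then $|J|^2e^{-b\phi_k}$ is integrable for all $b<1+\tau$, and $e^{k(\phi_k-\phi)}$ is integrable by definition. H\"older's inequality with $k\gg0$ shows that $|J|^2e^{-b\phi}$ is integrable for all $b<1+\tau$, as required.

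\medskip
\emph{Step 6: Conclusion.}

By Proposition \ref{lelong} and Skoda's lemma, all the ideals $\JJ(m\phi)$ are trivial. The hard Lefschetz theorem of \cite{DPS} then gives surjections
\[
H^0\big(W,\Omega_W^{n-j}(m\pi^*L)\big)\longrightarrow H^j\big(W,K_W+m\pi^*L\big)
\]
for divisible $m>0$. The polynomial $\chi(W,K_W+m\pi^*L)$ takes the value $(-1)^n$ at $0$. So for some $j$, the left hand side is non-zero for infinitely many $m$. By \cite[Lemma 4.1]{LP}, there is an invertible subsheaf $\OO_W(M)$ of a tensor power of $\Omega^1_W$ with $|M+m\pi^*L|\neq\emptyset$ for infinitely many $m$.

By \cite[Theorem 1.4]{Ou}, every quotient of $T_X$ has non-negative degree on every movable class. Maximal slopes are additive under tensor products \cite{GKPb}, so $-\pi_*M$ is pseudo-effective by \cite{BDPP}. Write $-\pi_*M\sim_\Q aL+G$ as in \eqref{dec}. Then $(m-a)L$ is $\Q$-effective for infinitely many $m$. This is the desired contradiction.
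\end{proof}

\section{Sections of Bounded Degree}\label{s5}

\noindent
In this section we prove the uniform bound in the rationally connected case.

\begin{theorem}\label{rc}
Theorem \ref{A} holds for rationally connected pairs.
\end{theorem}

We begin with the semiample case. The bound on the moduli part in the next proof is known \cite{OAId}. We derive the form we need from (R3).

\begin{lemma}\label{semi}
For every $n$ there is $m\geq 1$ such that $|-mK_X|\neq\emptyset$ for every klt variety $X$ of dimension $n$ with $-K_X$ semiample.
\end{lemma}

\begin{proof}
Let $g\colon X\to Y$ be the contraction defined by $-K_X$. By (R3) we may assume that $\dim Y>0$, and there is a bounded $r$ such that $rK_X$ is trivial on the generic fibre. So we can write the canonical bundle formula as
\[
rK_X\sim rg^*(K_Y+B_Y+\bM_Y).
\]
This g-pair is klt and its anti-log canonical divisor is ample. So $Y$ is of Fano type.

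Let $\theta$ be the coefficient of $\bM$ along a prime divisor $P$ on a smooth model to which $\bM$ descends. We bound its denominator. Cutting by general hyperplanes, we may assume that the base is a curve with local coordinate $t$ at $P$. The moduli part depends only on the generic fibre. After a relative MMP, we may thus compute it on a $\Q$-factorial dlt model $(\mathcal X,S)$, where $S$ is the reduced fibre over $P$ and $K_{\mathcal X}+S\sim_\Q0$ near $S$. On this model the discriminant has coefficient one. So near $S$ there is a rational $r$-canonical form $\Omega$ with $\dv\Omega+rS=r\theta\dv t$.

By adjunction, $S$ with its different is a connected slc Calabi--Yau pair with standard coefficients. These lie in a finite set by the global ACC. By (R3), there is a bounded even multiple $p$ of $r$ such that $\OO(p(K_{\mathcal X}+S))|_S$ is invertible and has a generator $e$ away from a subset of codimension two in $S$.

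Make a base change $t=s^l$ with $l\theta\in\Z$ and normalise. We obtain a crepant cover $(\widetilde{\mathcal X},\widetilde S)$ on which $s^{-pl\theta}\Omega^{p/r}$ generates $p(K_{\widetilde{\mathcal X}}+\widetilde S)$. The variety $\widetilde{\mathcal X}$ is of klt type, hence Cohen--Macaulay. So its connected fibre $\widetilde S$ is connected in codimension one. It follows that on $\widetilde S$ this generator is a constant multiple of the pull-back of $e$. In particular it is invariant under the $l$-th roots of unity, which means that $p\theta\in\Z$. Thus $p\bM$ is b-Cartier.

Finally, let $1-u$ be the coefficient of $B_Y$ along a prime divisor of $Y$, and let $k$ be the multiplicity of a component of the fibre over it. Then $0<u\leq1/k$. As $rK_X$ is integral, $pku\in\Z$. So (R6) applies to $(Y,B_Y+\bM)$, and we pull the resulting section back to $X$.
\end{proof}

The next lemma replaces arbitrary singularities by bounded ones.

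\begin{lemma}\label{round}
Given $n$ and an admissible set $I$, there is $\eta\in(0,1)$ with the following property. Let $X$ be gCY of dimension $n$ and let $B$ have coefficients in $I$. Suppose that there is an lc g-pair $(X,C+\mathbf N)$ with
\[
K_X+C+\mathbf N_X\equiv0,\qquad C\geq(1-\eta)B .
\]
Then there are an $\eta$-lc gCY variety $X'$ birational to $X$ and an lc pair $(X',B')$ such that:
\begin{itemize}
\item[(1)] $-(K_{X'}+B')$ is nef, and every coefficient of $B'$ is $1$ or a coefficient of $B$;
\item[(2)] $|-m(K_{X'}+B')|\neq\emptyset$ implies $|-m(K_X+B)|\neq\emptyset$, for every $m\geq1$;
\item[(3)] $A_{X',B'}\leq A_{X,B}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a klt g-pair with $K_X+C_0+\mathbf N_{0,X}\equiv0$. We first achieve everything except the $\eta$-lc condition. For small $s>0$, the g-pair
\[
\Big(X,\ \tfrac12(C+C_0)+s(C-B)+\tfrac12(\mathbf N+\mathbf N_0)+s\mathbf N\Big)
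\]
is klt, and its log canonical class is $-s(K_X+B)$. By (R1), some $-(K_X+B)$-MMP terminates, say on $X'$. The g-pair $(X',C'+\mathbf N)$ is lc, hence so is $(X',(1-\eta)B')$. For $\eta$ small in terms of $n$ and $I$, the ACC for log canonical thresholds shows that $(X',B')$ is lc.

Suppose that the MMP ends with a fibre space, with general fibre $F$. Then $K_{X'}+B'$ is relatively ample, whereas $-(K_{X'}+(1-\eta)B')$ is pseudo-effective. So $K_F+cB'|_F\equiv0$ for some $c\in[1-\eta,1)$, and $B'|_F\neq0$. This is impossible for small $\eta$. Indeed, along a sequence of examples with $c$ increasing strictly to $1$, the coefficients would form an infinite DCC set, contrary to the global ACC. So $-(K_{X'}+B')$ is nef, and (2) and (3) follow from the negativity lemma.

Now let $\mathcal E$ be the finite set of prime divisors over $X$ with $A_{X,C_0+\mathbf N_0}<1$. All models below arise by birational contractions and by extracting members of $\mathcal E$. The fixed g-pair therefore has an effective crepant boundary on each of them, so they are gCY.

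Let $\mathcal E'=\{E\in\mathcal E\mid A_{X',B'}(E)<\eta\}$, and let $X''\to X'$ extract its exceptional members. Let $C''$ be the crepant pull-back of $B'$. Define $B''$ by raising the coefficients of all members of $\mathcal E'$ in $C''$ to $1$. Then $(1-\eta)B''\leq C''\leq B''$, and $-(K_{X''}+C'')$ is nef. If $B''\neq C''$, apply the first part of the proof to $(X'',B'')$ and repeat. Each repetition increases the number of members of $\mathcal E$ with log discrepancy zero. So eventually $B''=C''$.

At that point $X''$ is $\eta$-lc. Indeed, a divisor with $A_{X''}(E)<\eta$ would belong to $\mathcal E'$. It would thus lie on $X''$, which is absurd. So $(X'',B'')$ is the required pair.
\end{proof}

\begin{proposition}\label{ind}
Fix $n$ and $\epsilon>0$.
\begin{itemize}
\item[(a)] There is $m=m(n)$ such that $|-mK_X|\neq\emptyset$ for every gCY variety $X$ of dimension $n$.
\item[(b)] There is $m=m(n,\epsilon)$ such that $|mN|\neq\emptyset$ for every nef integral divisor $N$ on an $\epsilon$-lc gCY variety of dimension $n$.
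\end{itemize}
\end{proposition}

\begin{proof}
Both statements are trivial for $n=0$. Assume that (b) holds in dimension less than $n$, for every $\epsilon$.

\medskip
\emph{Claim:} Let $X$ be an $\epsilon$-lc gCY variety of dimension $n$ with $K_X$ not pseudo-effective. Let $N$ be an integral divisor such that $N_0=N+a_0K_X$ is nef for some $a_0\in\Q_{\geq0}$. Put $a=a(N)$. Then $ma\in\Z$ and $|m(N+aK_X)|\neq\emptyset$ for some $m=m(n,\epsilon)$.
\medskip

For rational $a'>a$, an MMP for the $\epsilon$-lc g-pair $(X,\overline{N_0}/(a'-a_0))$ ends with an $\epsilon$-lc Mori fibre space. As in Lemma \ref{thr}, we conclude that $qa\in\Z$, where $q=q(n,\epsilon)$ is given by Lemma \ref{mfs}.

If $a>a_0$, use (R1) to replace $X$ by a minimal model of $(X,\overline{N_0}/(a-a_0))$. This model is again $\epsilon$-lc and gCY, and the sections of the multiples of $N+aK_X$ do not change. The threshold $a$ does not change either, since the steps of the MMP remain negative when $a$ is slightly increased. In both cases $q(N+aK_X)$ is now nef and integral, with threshold zero. So we may assume that $N$ is nef and $a(N)=0$.

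Run a $(K_X+tN)$-MMP, with $t$ larger than $2n$ times the Cartier index of $N$. By the bound on lengths of extremal rays, it is an $N$-trivial $K_X$-MMP. It ends with an $\epsilon$-lc Mori fibre space $f\colon X'\to Z$ with $N'\equiv_Z0$. By Lemma \ref{mfs}, $qN'\sim f^*N_Z$ with $N_Z$ nef and integral. The base $Z$ is gCY by the canonical bundle formula, and it is $\delta(n,\epsilon)$-lc by (R4). Statement (b) for $Z$ proves the Claim.

\medskip
\emph{Proof of (a).} By Lemma \ref{round} with $B=0$, we may assume that $L=-K_X$ is nef. By Theorem \ref{psef}, $L\sim_\Q D\geq0$. If $(X,D)$ is klt, then (R2) applied to $(X,(1+s)D)$ for small $s>0$ shows that $L$ is semiample. In this case we conclude by Lemma \ref{semi}.

Otherwise let $c\leq1$ be the log canonical threshold of $D$, and let $S$ be a divisor computing it. If $S$ is exceptional, extract it. The resulting variety $X_1$ is gCY, as one sees from the g-pair $(X,c'D+(1-c')\overline L)$ with $c'$ slightly smaller than $c$. Apply Lemma \ref{round} to $B=S$ and the crepant pull-back of $(X,cD+(1-c)\overline L)$. We obtain an $\eta$-lc variety $X'$, with $\eta=\eta(n)$, and a reduced divisor $B'$ such that $N=-(K_{X'}+B')$ is nef.

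By property (3), the pair $(X',B')$ is not klt. So $B'\neq0$, and $K_{X'}$ is not pseudo-effective. For $a=a(N)$, the divisor
\[
N+aK_{X'}=(1-a)N-aB'
\]
is pseudo-effective, so $a<1$. By the Claim, $m(1-a)$ is an integer between $1$ and $m$, and $|m(1-a)N|\neq\emptyset$. Thus $|m!\,N|\neq\emptyset$, and therefore $|-m!\,K_X|\neq\emptyset$.

\medskip
\emph{Proof of (b).} If $K_X$ is not pseudo-effective, write $mN=m(N+aK_X)+ma(-K_X)$ and combine the Claim with (a).

Otherwise $K_X\equiv0$. Being uniruled, $X$ is not canonical. Let $\pi\colon X_1\to X$ extract a divisor $E$ with $A_X(E)<1$. Then $X_1$ is $\epsilon$-lc and gCY, and $K_{X_1}\equiv-bE$ with $b>0$. Write $N_1=\lceil\pi^*N\rceil=\pi^*N+eE$. Then $N_1+\frac ebK_{X_1}$ is nef, so the Claim applies to $N_1$. Pushing forward, we get $|m(N+aK_X)|\neq\emptyset$ with $ma\in\Z_{\geq0}$. We conclude by (a) as before.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{rc})]
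After a small modification we may assume that $X$ is $\Q$-factorial. Put $L=-(K_X+\Delta)$. The g-pair $(X,\Delta+\overline L)$ shows that $X$ is gCY. Let $\eta=\eta(n,I)$ be as in Lemma \ref{round}.

By the DCC, only finitely many of the intervals $[(1-\eta)^{j+1},(1-\eta)^j]$ meet $I$. As $I$ is closed, each of these contains a largest element of $I$. These elements form a finite set $I_0\subseteq\Q$. Round the non-zero coefficients of $\Delta$ up to $I_0$. We get a divisor $B$ with $(1-\eta)B\leq\Delta\leq B$.

Apply Lemma \ref{round} with $C=\Delta$ and $\mathbf N=\overline L$. A fixed multiple of $-(K_{X'}+B')$ is a nef integral divisor on an $\eta$-lc gCY variety. By Proposition \ref{ind}(b), there is $m=m(n,I)$ with $|-m(K_{X'}+B')|\neq\emptyset$. Hence $|-m(K_X+B)|\neq\emptyset$, and so $|-m(K_X+\Delta)|\neq\emptyset$.
\end{proof}

We close this section with the examples announced in the introduction.

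\begin{example}\label{ex1}
Let $\mathcal E$ be the non-split extension of $\OO$ by $\OO$ on an elliptic curve, and let $X=\mathbb P(\mathcal E)$. Then $-K_X\sim2C$ is nef, where $C$ is the distinguished section. The only member of $|-mK_X|$ is $2mC$. So no section in Theorem \ref{A} defines a log canonical Calabi--Yau pair.
\end{example}

\begin{example}\label{ex2}
On $\mathbb P^1$ let $\Delta=\frac12P_1+\frac12P_2+bP_3+b'P_4$ with $b,b'>0$ and $b+b'\leq1$. For even $m$, the system $|-m(K_{\mathbb P^1}+\Delta)|$ is non-empty if and only if $\lceil mb\rceil+\lceil mb'\rceil\leq m$. No single $m$ works for all pairs $(b,b')=(\frac1k,1-\frac1k)$, so the DCC is needed. No single $m$ works for rational sequences $b\uparrow\alpha$ and $b'\uparrow1-\alpha$ with $\alpha$ irrational. So irrational accumulation points must be excluded as well.
\end{example}

\begin{example}\label{ex3}
Let $H=\{z\mapsto\zeta z+c\mid\zeta^k=1,\ c\in\C\}$ act on $\mathbb P^1$. The translation invariant sections of $-mK_{\mathbb P^1}$ are the multiples of $\partial_z^m$. They are $H$-invariant only if $k$ divides $m$. So Theorem \ref{C} fails for semidirect products $R\ltimes U$.

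Next, let $D=\frac12(P-Q)$ on an elliptic curve, where $P-Q$ is not torsion. This sub-pair has positive log discrepancies and $-(K+D)$ is nef, but no multiple of it has a section.
\end{example}

\section{Proof of the main results}

\subsection{Proof of Theorem A}
Theorem \ref{rc} proves the statement for rationally connected pairs, in all dimensions and for all admissible sets. Theorem \ref{red} gives the general case.\hfill$\square$

\subsection{Proof of Theorem C}
The main assertion follows from Theorem \ref{A} and Corollary \ref{equiv}. Finite groups clearly have the required form. If $H$ is a nilpotent linear algebraic group, take a Levi decomposition $H=R\ltimes U$. The identity component of $R$ is a torus. The reductive group $R$ acts unipotently, hence trivially, on $\operatorname{Lie}U$. So $H=R\times U$.\hfill$\square$

\subsection{Proof of Corollary B}
This is the case $\Delta=0$ of Theorem \ref{A}.\hfill$\square$

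\end{document}
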